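\documentclass[reqno,12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem*{Remarks}{Remarks}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\G}{\mathbf G}
\newcommand{\calT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hg}{Hg}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}
\title{On the algebraic independence of periods\\ and of values of $G$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
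\maketitle

\begin{abstract}
Let $A$ be a simple abelian variety without complex multiplication whose moduli, or whose period point, are algebraic. Apart from the Hilbert--Blumenthal and quaternionic types, we prove that three of the moduli and period quotients of $A$ are algebraically independent. For abelian varieties of Picard type and dimension $g$ we obtain $g$ such numbers, and for K3 surfaces up to six. As an application we get systems of $G$-functions whose values have arbitrarily large transcendence degree, including at the transcendental points where the period map is algebraic. Everything follows from one inequality on rational subspaces of homology. Over $\Qb$ it comes with a measure of simultaneous approximation.
\end{abstract}

\section{Introduction}

This paper is concerned with the algebraic independence of values of $G$-functions of geometric origin. A $G$-function is a power series with algebraic coefficients which satisfies a linear differential equation over $\Qb(z)$, and for which the conjugates and the common denominators of the coefficients grow at most geometrically. Fischler and Rivoal \cite{FR} described the ring $\G$ of values of the analytic continuations of these functions at algebraic points, and identified its field of fractions with a set of limits of Ap\'ery type. Their structure theorems do not say how large $\G$ is. In \cite{FR2} they point out that no three algebraically independent elements of $\G$ were known.

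The periods of abelian varieties over $\Qb$ are integrals of algebraic functions, so they lie in $\G$. Chudnovsky \cite{Chud} proved that two of them are algebraically independent (see the survey \cite{Wsurvey}), and Andr\'e \cite{AndCrelle} reproved the elliptic case with $G$-functions. In a family of abelian varieties the periods satisfy a differential system solved by $G$-functions, and two kinds of fibres are of arithmetic interest: those where the parameter is algebraic, and those where the period point is algebraic. We treat both.

Throughout, $\Qb\subset\C$ and transcendence degrees are taken over $\Q$. For a complex abelian variety $X$ we write $H=H_1(X,\Q)$, and $F^0$ for the kernel of $H_\C\to\Lie X$. We denote by $K_X$ the smallest algebraically closed subfield of $\C$ over which $X$ has a model. The periods of $X$ are the integrals $\int_\gamma\eta$ with $\gamma\in H$ and $\eta\in H^1_{dR}(X/K_X)$.

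\begin{defi}
We let $t(X)$ be the transcendence degree of the field generated by $K_X$ and by the quotients of periods of $X$. We call $X$ \emph{admissible} if at least one of the following holds:
\begin{enumerate}
\item[{\rm(dR)}] $K_X=\Qb$;
\item[{\rm(B)}] the subspace $F^0$ is spanned by elements of $H\otimes\Qb$.
\end{enumerate}
\end{defi}

Condition (B) says that $X$ corresponds to an algebraic point of the Siegel half-space. By Shiga--Wolfart \cite{SW} and Cohen \cite{Cohen}, who generalized Schneider's theorem on the modular invariant, both conditions hold exactly when $X$ has complex multiplication. So in case (B) the moduli are transcendental in general. Our first result is the following.

\begin{theo}\label{th:three}
Let $A$ be an admissible simple abelian variety of dimension $g$ without complex multiplication. Then $t(A)\geq3$, except perhaps when $\End(A)\otimes\Q$ is a totally real field of degree $g$, or a totally indefinite quaternion algebra over a totally real field of degree $g/2$. In these two cases $t(A)\geq2$.
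\end{theo}

In particular $t(A)\geq 3$ whenever $A$ is admissible, $g\ge2$ and $\End(A)=\Z$. An example of type (B) is the surface with period point $i\bigl(\begin{smallmatrix}\sqrt5&\sqrt2\\ \sqrt2&\sqrt3\end{smallmatrix}\bigr)$. For unitary types we can do much better.

\begin{theo}\label{th:unitary}
Let $\K$ be an imaginary quadratic field and $E$ an elliptic curve with complex multiplication by $\K$. Let $A$ be an admissible abelian variety of dimension $g$ on which $\K$ acts with signature $(g-q,q)$, where $1\le q<g/2$. If $\Hom(A,E)=0$, then $t(A)\geq g/q$.
\end{theo}

For the Picard type $q=1$ this gives $t(A)\geq g$. No larger bound holds for the whole class, since it contains varieties with complex multiplication, and these satisfy $t(A)\leq g$.

For even $n$ put $x_n=2^n/\binom n{n/2}$. Let $b_m=x_{m-2}$ if $m$ is even, and $b_m=x_{m-1}-1/x_{m-1}$ if $m$ is odd.

\begin{theo}\label{th:K3}
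Let $\Sigma$ be a projective K3 surface over an algebraically closed field $K\subset\C$. Assume that $K=\Qb$, or that the line $H^{2,0}$ is spanned by an element of $H^2(\Sigma,\Qb)$. Assume that the transcendental part of $H^2(\Sigma,\Q)$ has dimension $m$ and only scalar Hodge endomorphisms. Then the field generated by $K$ and by the numbers $\frac1{2i\pi}\int_\gamma\eta$, with $\gamma\in H_2(\Sigma,\Q)$ and $\eta\in H^2_{dR}(\Sigma/K)$, has transcendence degree at least $b_m$.
\end{theo}

The transcendence degree is thus at least $3$, $4$, $5$, $6$ as soon as $m\geq5$, $8$, $12$, $18$ respectively.

We now return to $G$-functions. Let $\mathcal A$ be an abelian scheme over a smooth curve $\mathcal C$ over $\Qb$, with an action of $\K$ of signature $(g-q,q)$, $q\geq 1$. Let $o\in \mathcal C(\Qb)$ be a point whose fibre has complex multiplication. After shrinking $\mathcal C$, choose an \'etale function $z$ vanishing at $o$ and a basis of $H^1_{dR}(\mathcal A/\mathcal C)$. Let $Y(z)$ be the solution matrix of the Gauss--Manin system with $Y(0)=I$. Its entries are $G$-functions \cite[Appendix to Chapter V]{AndBook}.

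\begin{coro}\label{cor:G}
Let $x\in\mathcal C(\C)$ be such that $\mathcal A_x$ is admissible and $\Hom(\mathcal A_x,\mathcal A_o)=0$. Continue $Y$ analytically along any path from $o$ to $x$. Then at least $g/(2q)$ numbers among $z(x)$ and the entries of $Y(z(x))$ are algebraically independent.
\end{coro}

Curves in Picard modular varieties provide such families with $q=1$ and any $g$.

All these statements come from a single inequality. De Rham homology is a $K_X$-structure on $H_\C$. Given a rational subspace $\Lambda\subset H$ of dimension $r$, write a basis of $\Lambda_\C$ in a de Rham basis, in such a way that the resulting $r\times 2\dim X$ matrix $\Theta$ has an identity submatrix of size $r$. Then $K_X(\Theta)$ is the field of definition of $\Lambda_\C$. We denote its transcendence degree by $t(X,\Lambda)$.

\begin{defi}
Let $k=\dim X$ and $0<r<2k$. The \emph{defect} of $\Lambda$ is
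$$c=r-2\dim(\Lambda_\C\cap F^0).$$
We call $\Lambda$ \emph{semistable} if $\dim(\Lambda\cap H_1(Y,\Q))\leq\frac rk\dim Y$ for every abelian subvariety $Y$ of $X$.
\end{defi}

The defect is the codimension in $\Lambda_\R$ of its largest complex subspace. It measures how far $\Lambda$ is from being the homology of an abelian subvariety.

\begin{theo}\label{th:main}
Let $X$ be admissible and $\Lambda$ semistable. Then $c>0$; put
$$\beta=\frac{r(2k-r)}{ck}.$$
\begin{enumerate}
\item[$(i)$] We have $t(X)\geq t(X,\Lambda)\geq\beta$.
\item[$(ii)$] If $K_X=\Qb$, then for every $\eps>0$ there is $C>0$ such that
$$\|\Theta-\zeta\|\geq\exp\bigl(-C(d(1+h))^{1+1/\beta+\eps}\bigr)$$
for every matrix $\zeta$ with entries in a number field of degree $d$ and of absolute logarithmic height at most $h$.
\end{enumerate}
\end{theo}

\begin{Remarks}
a) In a preprint dated 11 December 2026, OpenAI has announced a general theorem on algebraic relations among periods \cite[Theorem 7.3]{OpenAI}. We know it only through \cite{Xiang,CMdeg,Ising}, where it and related results are applied to Gamma values, logarithms, odd zeta values and other periods of varieties over $\Qb$. If confirmed, it should give case (dR) of Theorems \ref{th:three}--\ref{th:K3} with better bounds, and we claim no priority for that case. We do not use it. The period conjecture over $\Qb$ concerns neither case (B), where the moduli are transcendental, nor the measure $(ii)$. To our knowledge these two parts are new.

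b) Andr\'e's generalized period conjecture \cite[\S23.4]{AndMot} predicts that $t(A)+1$ is at least the dimension of the Mumford--Tate group of $A$. Our bounds fall short of this in general. See \cite{Fonseca} for the translation into values of modular functions and their derivatives, and \cite{KSV} for results on linear relations.

c) The outline of the proof is that of Waldschmidt \cite{WActa}: an auxiliary function given by the box principle, a zero estimate stable under perturbation, and Philippon's criterion. The new ingredient is the counting in \S\ref{sec:small}. We use theta functions of small level and of large degree in the vector variables. On the real torus defined by $\Lambda$ they oscillate slowly along the complex directions of $\Lambda_\R$, so few conditions suffice to make them very small. The count is similar in spirit to the eigenvalue counts of Demailly \cite{Dem}.
\end{Remarks}

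Here is the plan. Elementary facts on semistability and two theorems of Philippon are gathered in \S\ref{sec:tech}. The functions we work with are built in \S\ref{sec:theta}. The auxiliary function is constructed in \S\ref{sec:small}, and its order of vanishing is bounded in \S\ref{sec:zero}. We prove Theorem \ref{th:main} in \S\ref{sec:main} and deduce the other statements in \S\ref{sec:appl}. Some open problems are listed in \S\ref{sec:persp}.

\section{Technical lemmas}\label{sec:tech}

\subsection{Semistable subspaces}

Each of the conditions (dR) and (B) is stable under isogenies, products and passage to abelian subvarieties.

\begin{lem}\label{lem:ss}
Let $\Lambda\subset H$ be semistable.
\begin{enumerate}
\item[$(i)$] We have $c>0$ and $t(X,\Lambda)\leq t(X)$.
\item[$(ii)$] The orthogonal $\Lambda^\perp$ for a polarization is semistable of dimension $2k-r$. It has the same defect and the same field of definition as $\Lambda$.
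\item[$(iii)$] The subspace $\Lambda^n\subset H_1(X^n,\Q)$ is semistable of defect $nc$. It has the same $\beta$ and the same field of definition as $\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
$(i)$ If $c=0$, then $\Lambda$ is the homology of an abelian subvariety of dimension $r/2$, and semistability forces $r\geq2k$. The entries of $\Theta$ are rational functions of the periods, homogeneous of degree $0$.

$(ii)$ Up to a scalar factor, the polarization is $K_X$-rational on de Rham homology. This gives the assertion on fields. Since $F^0$ is Lagrangian,
$$\dim(\Lambda^\perp_\C\cap F^0)=k-r+\dim(\Lambda_\C\cap F^0),$$
so the defects agree. If $Y$ has dimension $y$ and $Y^\perp$ is its complement, then
$$\dim(\Lambda^\perp\cap H_1(Y))=2y-r+\dim(\Lambda\cap H_1(Y^\perp))\leq 2y-r+\frac rk(k-y)=\frac{2k-r}k\,y.$$

$(iii)$ Filter a sub-Hodge structure of $H^n$ by its intersections with the $H^i\times 0$. The graded pieces are sub-Hodge structures of $H$, and we add the corresponding inequalities. The rest is clear.
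\end{proof}

\begin{lem}\label{lem:sym}
Consider a set of linear automorphisms of $H$ which preserve $\Lambda$ and permute the sub-Hodge structures. If $0$ and $H$ are the only sub-Hodge structures stable under all of them, then $\Lambda$ is semistable.
\end{lem}

\begin{proof}
On sub-Hodge structures put $\phi(H')=\dim(\Lambda\cap H')-\frac r{2k}\dim H'$. Then
$$\phi(H'+H'')+\phi(H'\cap H'')\geq\phi(H')+\phi(H'').$$
So among those where $\phi$ is maximal there is a largest one. It is stable under the given automorphisms, hence equal to $0$ or $H$, and therefore $\max\phi=0$.
\end{proof}

\subsection{Two theorems of Philippon}

The first is a special case of \cite[Th\'eor\`eme 2.11]{PhCrit}.

\begin{theo}[Philippon]\label{th:crit}
Let $\omega\in\C^n$, $t\in\N$, $\kappa>t+1$ and $C>0$. Assume that for every large integer $\delta$ there are finitely many polynomials in $\Z[X_1,\ldots,X_n]$, of degree and logarithmic height at most $C\delta\log\delta$, with the following properties: their values at $\omega$ have modulus at most $\exp(-\delta^\kappa/2)$, and they have no common zero within distance $e^{-\delta}$ of $\omega$. Then $\Q(\omega)$ has transcendence degree greater than $t$.
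\end{theo}

The second is a special case of \cite[Th\'eor\`eme 2.1]{PhZero}.

\begin{theo}[Philippon]\label{th:zero}
Let $G$ be a connected commutative complex algebraic group of dimension $n$, embedded in a projective space. Let $W\subset\Lie G$ be a subspace and $\Phi\subset G$ a finite subgroup. Suppose that a form of degree $\delta$, not identically zero on $G$, vanishes along $W$ to order greater than $nT$ at each point of $\Phi$. Then there is a connected algebraic subgroup $G'\neq G$ such that
$$T^\rho\,\operatorname{card}\bigl(\Phi/(\Phi\cap G')\bigr)\,\deg\overline{G'}\leq C\,\delta^{\,n-\dim G'},\qquad \rho=\dim W/(W\cap\Lie G').$$
The constant $C$ is bounded in terms of $n$, of $\deg\overline G$ and of the degree of a complete system of addition formulas.
\end{theo}

\section{Theta functions on the universal vector extension}\label{sec:theta}

From now on $\delta$ is a large integer and $D$ is an integer with $1\le D\leq\delta$. The letter $C$ denotes positive constants, independent of $\delta$ and $D$, which may change from line to line.

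\subsection{The covariant derivative}

Let $p:G\to X$ be the universal vector extension of $X$ \cite{MM}. It is defined over $K_X$, and its Lie algebra is the de Rham homology of $X$. We have $G(\C)=H_\C/\Gamma$ with $\Gamma=H_1(X,\Z)$, and every regular function on $G$ is constant \cite{Brion}. Let $\overline G\to X$ be the projective bundle compactifying $G$, and $Z$ its divisor at infinity.

Fix a symmetric very ample line bundle $L$ on $X$ over $K_X$. Fix sections $x_0,\ldots,x_k$ of $L$ over $K_X$ without common zero, with $x_0(0)\neq0$. Fix $b\geq4$ such that $p^*L^{b-1}(Z)$ is very ample, and embed $\overline G$ by means of $\mathcal M=p^*L^b(Z)$.

Choose coordinates $z\in\C^k$ on $\Lie X$ in which the Riemann form of $L$ is $z\cdot\overline{z'}$. Then $H_\C$ has coordinates $(z,w)\in\C^{2k}$ such that $H_\R=\{w=\overline z\}$ and $F^0=\{z=0\}$. Complex conjugation is $(z,w)\mapsto(\overline w,\overline z)$. The sections of $p^*L^D(\delta Z)$ form the space $\calT(D,\delta)$ of entire functions $F(z,w)$ which are polynomials in $w$ of degree at most $\delta$ and satisfy
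$$F(z+\gamma,w+\overline\gamma)=\chi(\gamma)^D\exp\bigl(\pi D(z\cdot\overline\gamma+|\gamma|^2/2)\bigr)F(z,w)\qquad(\gamma\in\Gamma).$$
Here $\chi:\Gamma\to\{\pm1\}$ is the semicharacter of $L$. We write $\theta_i(z)\in\calT(1,0)$ for the function corresponding to $x_i$.

For $\xi=(z_\xi,w_\xi)\in H_\C$ put
$$\nabla_\xi=\partial_\xi-\pi D\,w\cdot z_\xi .$$
This operator maps $\calT(D,\delta)$ to $\calT(D,\delta+1)$, and
\begin{equation}\label{eq:comm}
[\nabla_\xi,\nabla_\eta]=\pi D\,(w_\eta\cdot z_\xi-w_\xi\cdot z_\eta).
\end{equation}
For $D=1$ it is an algebraic connection on $p^*L$ over $G_\C$. The obstruction to the existence of a connection is a coherent cohomology class, so there is also one defined over $K_X$. The two differ by a regular $1$-form on $G_\C$. This form is invariant, because regular functions are constant, so it is a linear form $\lambda$ on $H_\C$.

Let $\eps_1,\ldots,\eps_{2k}$ be a $K_X$-basis of $\Lie G$ whose first $k$ elements map to a basis of $\Lie X$. The functions
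$$y_i=\nabla_{\eps_i}\theta_0/\theta_0-\lambda(\eps_i)\qquad(1\le i\le k)$$
are rational on $G$, defined over $K_X$, and regular where $x_0\neq0$. Viewing $\eps_i$ as an invariant derivation, put $\mathfrak d_i=\eps_i+Dy_i$. For $F$ of level $D$ we then have
$$\mathfrak d_i(F/\theta_0^D)=(\nabla_{\eps_i}F-D\lambda(\eps_i)F)/\theta_0^D .$$

\subsection{A family of rational functions}\label{ssec:family}

For $j=(\alpha,\mu)\in\N^k\times\N^{k+1}$ with $|\alpha|\leq\delta$ and $|\mu|=D$, let
$$f_j=\mathfrak d_1^{\alpha_1}\cdots\mathfrak d_k^{\alpha_k}\bigl(x_0^{\mu_0}\cdots x_k^{\mu_k}/x_0^D\bigr)=F_j/\theta_0^D .$$

Let $u_1,\ldots,u_n$ generate the $K_X$-algebra of an affine neighbourhood of $0$ in $G\cap\{x_0\neq0\}$, and let them include the $x_i/x_0$ and the $y_i$. Each $\eps_lu_i$ is a polynomial in $u_1,\ldots,u_n$. Let $a$ be a finite list of elements of $K_X$ containing the coefficients of these polynomials and the numbers $u_i(0)$.

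We enlarge $a$ so that $S=\operatorname{Spec}\Q[a]$ is smooth and all our algebraic data extend over $S$, with the properties stated above on every fibre. The data are $X$, $L$, $G$, $\overline G$, the embedding with its addition formulas, the connection, and the $x_i$, $\eps_l$, $u_i$. We regard $a$ as a point of $S(\C)$, and an index $s$ denotes specialization at $s\in S(\C)$. In case (dR) the set $S(\C)$ is finite.

\begin{lem}\label{lem:basis}
\begin{enumerate}
\item[$(i)$] There are at least $(D\delta)^k/k!^2$ indices $j$. The $F_j$ belong to $\calT(D,\delta)$ and are linearly independent. The same holds on every fibre $G_s$.
\item[$(ii)$] For $\varrho\geq1$ and $\|u\|\leq\varrho$ we have $|F_j(u)|\leq\delta^{C\delta}\varrho^\delta\exp(CD\varrho^2)$.
\item[$(iii)$] Fix $C_0>0$, and let $\tau\in\N^r$ with $|\tau|\leq C_0\delta$. There is a polynomial $Q_{j,\tau}$ with integer coefficients, of degree at most $C\delta$ and logarithmic height at most $C\delta\log\delta$, such that
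$$Q_{j,\tau}(s,\Theta')=\Bigl(\prod_{i=1}^r\Bigl(\sum_l\Theta'_{il}\eps_l\Bigr)^{\tau_i}f_{j,s}\Bigr)(0)$$
for all $s\in S(\C)$ and all complex $r\times2k$ matrices $\Theta'$.
\end{enumerate}
\end{lem}

\begin{proof}
$(i)$ The polynomial $F_j$ has degree $|\alpha|$ in $w$, with leading part
$$(-\pi D)^{|\alpha|}\prod_i(w\cdot z_{\eps_i})^{\alpha_i}\ \theta_0^{\mu_0}\cdots\theta_k^{\mu_k}.$$
The $k$ linear forms $w\cdot z_{\eps_i}$ are independent. The monomials in the $\theta_i$ are independent because $(x_0:\cdots:x_k)$ maps $X$ onto $\mathbb P^k$. The argument applies to each fibre.

$(ii)$ Monomials of degree $D$ in the $\theta_i$ are bounded by $\exp(CD\varrho^2)$. By Cauchy's inequality on discs of radius $1/\delta$, each of the at most $\delta$ operators costs a factor $C\delta\varrho$.

$(iii)$ We apply at most $C\delta$ operators $\eps_l$ or $\mathfrak d_i$ to a monomial of degree at most $D$ in $\Z[a,u]$. Each of them raises the degree by at most $C$, and multiplies the sum of the moduli of the coefficients by at most $C\delta$. Finally we replace $u_i$ by $u_i(0)$.
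\end{proof}

\section{Small functions on a real subtorus}\label{sec:small}

In this section $\kappa>1$ is fixed and $U=\delta^\kappa$. Let $\mathbb T=\Lambda_\R/(\Lambda\cap\Gamma)$, a compact torus of dimension $r$. For a function $F$ of level $D$ put
$$\|F\|^2=\int_{\mathbb T}|F(z,\overline z)|^2e^{-\pi D|z|^2};$$
the integrand is periodic. For $\xi\in\Lambda_\C$ the operator $\nabla_\xi$ is tangent to $\mathbb T$, and integration by parts shows that its adjoint is $-\nabla_{\overline\xi}$. We put
$$\Lambda_0=\{\xi+\overline\xi:\ \xi\in\Lambda_\C\cap F^0\},$$
a real subspace of codimension $c$ in $\Lambda_\R$.

We consider functions $F\in\calT(D,\delta)$ such that, for some $M>0$,
\begin{equation}\label{eq:growth}
|F(u)|\leq M\varrho^\delta\exp(CD\varrho^2)\qquad(\varrho\geq1,\ \|u\|\leq\varrho).
\end{equation}

\subsection{Two bounds for derivatives}

\begin{lem}\label{lem:bern}
Let $F$ satisfy \eqref{eq:growth}, and let $v\in\Lambda_\R$ with $\|v\|\leq1$.
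\begin{enumerate}
\item[$(i)$] If $v\in\Lambda_0$, then $\|\nabla_vF\|\leq C\sqrt{D\delta}\,\|F\|$.
\item[$(ii)$] If $\|F\|\geq Me^{-U}$, then $\|\nabla_vF\|\leq C\sqrt{DU}\,\|F\|$.
\end{enumerate}
\end{lem}

\begin{proof}
$(i)$ Write $v=\xi+\overline\xi$ with $\xi\in\Lambda_\C\cap F^0$, and put $B=\nabla_\xi$. This is a derivative with respect to $w$, so $B^{\delta+1}F=0$. By \eqref{eq:comm} we have $BB^*-B^*B=\nu$, where $\nu=\pi D|w_\xi|^2$. Put $n_i=\|B^iF\|^2$. Then
$$n_i^2=|\langle B^{i-1}F,B^*B^iF\rangle|^2\leq n_{i-1}(n_{i+1}+\nu n_i).$$
Thus $n_i/n_{i-1}\leq n_{i+1}/n_i+\nu$ as long as $n_i\neq0$. Since $n_{\delta+1}=0$, we get $n_1\leq\delta\nu n_0$. Hence $\|B^*F\|^2\leq(\delta+1)\nu n_0$, and $\nabla_v=B-B^*$ gives the result.

$(ii)$ Let $n=\lceil U\rceil$. For $u=(z,w)$, the number $\nabla_v^nF(u)$ is the $n$-th derivative at $x=0$ of
$$x\longmapsto F(u+xv)\exp\bigl(-\pi D(x\,w\cdot z_v+x^2\,w_v\cdot z_v/2)\bigr).$$
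Let $u$ stay in a fundamental domain of $\mathbb T$, and apply Cauchy's inequality on the circle $|x|=\varrho=\sqrt{n/D}$. As $\delta\log\delta=o(U)$, we obtain
$$\|\nabla_v^nF\|\leq n!\,\varrho^{-n}M(C\varrho)^\delta e^{Cn}\leq M\bigl(C\sqrt{DU}\bigr)^n.$$
The operator $\nabla_v$ is skew-adjoint, so the sequence $\|\nabla_v^iF\|$ is logarithmically convex. Therefore
$$\|\nabla_vF\|\leq\|F\|\bigl(\|\nabla_v^nF\|/\|F\|\bigr)^{1/n}\leq eC\sqrt{DU}\,\|F\|.\qedhere$$
\end{proof}

\subsection{Counting the conditions}

Choose a basis $v_1,\ldots,v_r$ of $\Lambda_\R$ made of unit vectors, the first $r-c$ of which span $\Lambda_0$. Let $\Omega$ be a fixed cube for this basis, centred at $0$ and containing a fundamental domain of $\mathbb T$.

\begin{lem}\label{lem:count}
There are linear forms $\ell_1,\ldots,\ell_N$ on $\calT(D,\delta)$, with
$$N\leq C\delta^{(r-c)/2}D^{r/2}U^{c/2}\qquad\text{and}\qquad|\ell_i(F)|\leq\sup_\Omega|F|,$$
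such that every $F$ satisfying \eqref{eq:growth} has
$$\|F\|\leq\max\bigl(Me^{-U},\ C\max_i|\ell_i(F)|\bigr).$$
\end{lem}

\begin{proof}
Let $\eta>0$ be a small constant. Cut $\Omega$ into $N$ equal boxes, with sides at most $\eta/\sqrt{D\delta}$ in the first $r-c$ directions and at most $\eta/\sqrt{DU}$ in the others. We can do so with $N$ as stated. Let $\ell_i(F)$ be the mean value on the $i$-th box of
$$f=F(z,\overline z)e^{-\pi D|z|^2/2}.$$

The norm $\|f\|_2$ of $f$ in $L^2(\Omega)$ is comparable to $\|F\|$. On $\Omega$ we have
$$|\partial_vf|\leq|\nabla_vF|e^{-\pi D|z|^2/2}+CD|f|.$$
Assume $\|F\|\geq Me^{-U}$. Since $D\leq\sqrt{D\delta}$, Lemma \ref{lem:bern} gives $\|\partial_{v_i}f\|_2\leq C\sqrt{D\delta}\,\|f\|_2$ for $i\leq r-c$, and $\|\partial_{v_i}f\|_2\leq C\sqrt{DU}\,\|f\|_2$ for the other $i$.

Let $f^\flat$ be the step function equal to $\ell_i(F)$ on the $i$-th box. Poincar\'e's inequality on each box yields $\|f-f^\flat\|_2\leq C\eta\|f\|_2$, with $C$ independent of $\eta$. For $C\eta\leq1/2$ we conclude that $\|f\|_2\leq2\|f^\flat\|_2\leq C\max_i|\ell_i(F)|$.
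\end{proof}

\subsection{The auxiliary function}

\begin{prop}\label{prop:aux}
Assume $k\leq r<2k$ and $c>0$, and let $D=\lfloor\delta^{r/k-1}\rfloor$. Fix $C_0>0$ and $\kappa$ with
$$1<\kappa<1+\frac{\beta c}{c+2}.$$
For $\delta$ large there are integers $n_j$, not all zero, with $|n_j|\leq e^\delta$ and
$$\Bigl|\sum_jn_jQ_{j,\tau}(a,\Theta)\Bigr|\leq\exp(-\delta^\kappa/2)\qquad(|\tau|\leq C_0\delta).$$
\end{prop}

\begin{proof}
By Lemma \ref{lem:basis} there are at least $\delta^r/C$ functions $F_j$. Any $F=\sum n_jF_j$ with $|n_j|\leq e^\delta$ satisfies \eqref{eq:growth} with $M=\delta^{C\delta}$. Hence the vectors $(\ell_i(F))_i$ lie in a cube of $\R^{2N}$ of side $\delta^{C\delta}$. We cut this cube into at most $e^{4NU}$ cubes of side at most $e^{-U}$. Now $NU\leq C\delta^x$ with
$$x=\frac{r-c}2+\frac{r(r-k)}{2k}+\kappa\Bigl(1+\frac c2\Bigr),\qquad r+1-x=\frac{\beta c}2-(\kappa-1)\Bigl(1+\frac c2\Bigr)>0.$$
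On the other hand there are at least $\exp(\delta^{r+1}/C)$ integer vectors with $0\leq n_j\leq e^\delta$. Two of them fall into the same cube. Their difference gives $F\neq0$ with $|\ell_i(F)|\leq2e^{-U}$ for all $i$. By Lemma \ref{lem:count},
$$\|F\|\leq\delta^{C\delta}e^{-U}.$$

Let $\psi(x_1,\ldots,x_r)=(F/\theta_0^D)(\sum x_iv_i)$. On a fixed polydisc $|x_i|\leq2\varrho_0$, this function is holomorphic and bounded by $\delta^{C\delta}$. Its $L^2$ norm on $I=[-\varrho_0,\varrho_0]^r$ is at most $\delta^{C\delta}e^{-U}$.

Let $\psi_n$ be the part of its Taylor series of degree less than $n=\lceil2U\rceil$ in each variable. On $I$ we have $|\psi-\psi_n|\leq\delta^{C\delta}2^{-n}$, so $\psi_n$ also has $L^2$ norm at most $\delta^{C\delta}e^{-U}$. For polynomials of these degrees, the supremum on $I$ is at most $(Cn)^r$ times the $L^2$ norm. By Markov's inequality, each derivation multiplies the supremum by at most $n^2/\varrho_0$.

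Since $n$ is bounded by a power of $\delta$, all derivatives of $\psi$ at $0$ of order at most $C_0\delta$ are bounded by $\delta^{C\delta}e^{-U}$. The rows of $\Theta$ form another basis of $\Lambda_\C$, and passing to it costs a factor $C^\delta$.
\end{proof}

\section{A zero estimate}\label{sec:zero}

This is the only place where admissibility is used.

\begin{prop}\label{prop:zero}
Let $X$ be admissible and $\Lambda$ semistable with $k\leq r<2k$, and let $D=\lfloor\delta^{r/k-1}\rfloor$. There is $C_0>0$ with the following property. Let $\delta$ be large, let $s\in S(\C)$, and let $\Theta'$ be a complex matrix such that $(s,\Theta')$ is within distance $e^{-\delta}$ of $(a,\Theta)$. If the complex numbers $n_j$ are not all zero, then $\sum_jn_jQ_{j,\tau}(s,\Theta')\neq0$ for some $\tau$ with $|\tau|\leq C_0\delta$.
\end{prop}

\begin{proof}
Near $a$ we identify $H_1(X_s,\Z)$ with $\Gamma$, and hence $\Lie G_s$ with $H_\C$. The latter identification depends holomorphically on $s$. So the complex structures $J_s$ and $J$ of $X_s$ and $X$ on $H_\R$ differ by $O(e^{-\delta})$. Fix a basis $\lambda_1,\ldots,\lambda_r$ of $\Lambda\cap\Gamma$. The subspace $W\subset\Lie G_s$ spanned by the rows of $\Theta'$ has a basis $\lambda_i'=\lambda_i+O(e^{-\delta})$.

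Let $F=\sum n_jF_{j,s}$, which is non-zero by Lemma \ref{lem:basis}. Suppose that it vanishes at $0$ along $W$ to order greater than $2kT$, where $T\geq1$ is an integer. We shall show that $T\leq C\delta$.

\medskip\noindent
\emph{a) The obstructing subgroup.} Let $m=\lceil\sqrt{\delta/D}\rceil$, so that $\delta\leq Dm^2\leq4\delta$. The function
$$F(mz,mw)\,\theta_0(z)^{b\delta-Dm^2}$$
is a non-zero section of $\mathcal M_s^\delta$. For $\delta$ large, uniformly in $s$, it is given by a form of degree $\delta$. It vanishes along $W$ to order greater than $2kT$ at each point of $\Phi=G_s[m]$. Theorem \ref{th:zero} provides a subgroup $G'$, with a constant independent of $s$.

Let $Y=p(G')$, $H_Y=H_1(Y,\Q)$ and $k'=k-\dim Y$. The kernel of $G'\to Y$ is a vector space $V'$, so $G'$ and $Y$ have the same fundamental group. It follows that $\Lie G'=H_{Y,\C}+V'$. Hence $k'\geq1$, and $\Lie G_s/\Lie G'$ is the quotient of $(H/H_Y)_\C$ by a subspace of some dimension $\nu$. Thus $G'$ has codimension $2k'-\nu$, and $\Phi/(\Phi\cap G')$ has $m^{2k'}$ elements. Using $m^2\geq\delta/D$, we obtain
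\begin{equation}\label{eq:phil}
T^\rho\deg\overline{G'}\leq CD^{k'}\delta^{k'-\nu}\leq C\delta^{rk'/k-\nu}.
\end{equation}

Let $\varphi$ be the exterior product of a basis of $H_1(Y,\Z)$. For the metric given by the Riemann form of $L_s$, its norm is $\deg_LY/(\dim Y)!$. Moreover $\mathcal M$ is the product of the globally generated bundle $p^*L$ and a very ample bundle, so $\deg_LY\leq\deg\overline{G'}$. By \eqref{eq:phil},
\begin{equation}\label{eq:height}
\|\varphi\|\leq C\delta^r.
\end{equation}

\medskip\noindent
\emph{b) The space $H_Y$ is a sub-Hodge structure for $X$.} In case (dR) we have $s=a$ and there is nothing to prove. In case (B), let endomorphisms act on exterior powers as derivations. A real subspace is stable under a complex structure exactly when that structure kills the exterior product of a basis. So $J_s\varphi=0$, whence $\|J\varphi\|\leq C\delta^re^{-\delta}$. Now $J$ is a fixed matrix with algebraic entries, and $\varphi$ is an integral vector satisfying \eqref{eq:height}. By Liouville's inequality $J\varphi=0$ for $\delta$ large, as required.

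\medskip\noindent
\emph{c) Conclusion.} By b) and semistability, the image of $\Lambda$ in $H/H_Y$ has dimension $r'\geq rk'/k>0$. Number the $\lambda_i$ so that the integral vector $\varphi\wedge\lambda_1\wedge\cdots\wedge\lambda_{r'}$ is non-zero. By \eqref{eq:height}, $\varphi\wedge\lambda'_1\wedge\cdots\wedge\lambda'_{r'}$ is non-zero too. So the image of $W$ in $(H/H_Y)_\C$ has dimension at least $r'$, and
$$\rho\geq r'-\nu\geq rk'/k-\nu.$$
If $\rho\geq1$, then \eqref{eq:phil} gives $T^\rho\leq C\delta^\rho$, and we are done.

If $\rho=0$, then $\lambda_1'\in\Lie G'$. The projection $H_\C\to\Lie X_s=H_\R$ sends $\Lie G'$ to $H_{Y,\R}$, and sends $\lambda_1'$ to $\lambda_1+O(e^{-\delta})$. Thus $\|\varphi\wedge\lambda_1\|\leq C\delta^re^{-\delta}$. This is impossible for a non-zero integral vector.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

By Lemma \ref{lem:ss} we may assume $r\geq k$, and replace $(X,\Lambda)$ by any of its powers. These operations leave $\beta$ unchanged. They replace $\Theta$ by a matrix of rational functions of $\Theta$ over $K_X$, regular at $\Theta$, so they affect only the constant in $(ii)$.

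Fix any $\kappa$ with $1<\kappa<1+\beta$. Taking a power makes $c$ as large as we wish, so we may assume $\kappa<1+\beta c/(c+2)$. Take $C_0$ from Proposition \ref{prop:zero} and the integers $n_j$ from Proposition \ref{prop:aux}, and put
$$Q_\tau=\sum_jn_jQ_{j,\tau}\qquad(|\tau|\leq C_0\delta).$$
To these polynomials we add a fixed finite set of generators, with integer coefficients, of the ideal of relations among the entries of $a$.

All polynomials of this family have degree at most $C\delta$ and logarithmic height at most $C\delta\log\delta$. Their values at $\omega=(a,\Theta)$ are at most $\exp(-\delta^\kappa/2)$ in modulus. By Proposition \ref{prop:zero} they have no common zero within distance $e^{-\delta}$ of $\omega$.

\medskip

$(i)$ Suppose that $t=t(X,\Lambda)<\beta$, and choose $\kappa>t+1$. Theorem \ref{th:crit} shows that $\Q(\omega)$ has transcendence degree greater than $t$. This is absurd, since $\Q(\omega)\subset K_X(\Theta)$.

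\medskip

$(ii)$ Here the entries of $a$ are algebraic. Fix $0<\eta<\kappa-1$. Put $B=d(1+h)$ and $\delta=\lceil C_1B^{1/(\kappa-1-\eta)}\rceil$, where $C_1$ is a large constant. Suppose that $\|\Theta-\zeta\|\leq\exp(-\delta^\kappa)$. Then some $Q_\tau(a,\zeta)$ is non-zero, and its modulus is at most $\exp(-\delta^\kappa/3)$. By Liouville's inequality it is at least
$$\exp(-CB\delta\log\delta)\geq\exp(-C\delta^{\kappa-\eta}\log\delta),$$
a contradiction if $C_1$ is large. Hence $\|\Theta-\zeta\|\geq\exp(-CB^{\kappa/(\kappa-1-\eta)})$. The exponent tends to $1+1/\beta$ as $\kappa\to1+\beta$ and $\eta\to0$. \qed

\section{Subspaces with small defect}\label{sec:appl}

It remains to exhibit semistable subspaces for which $\beta$ is large. Note that $\beta$ does not change when $r$, $k$ and $c$ are multiplied by a common factor.

\subsection{Proof of Theorem \ref{th:three}}

Let $R$ be the commutant of $\End(A)$ in $\End_\Q H_1(A,\Q)$. Since $\End(A)\otimes\Q$ is the commutant of the Hodge group $\Hg$, the algebra $R$ is spanned by $\Hg(\Q)$. It is simple. Let $\K$ be its centre and $m^2$ its dimension over $\K$; we have $m\geq2$ because $A$ has no complex multiplication. A polarization defines an involution $\dagger$ of $R$, with $uu^\dagger=1$ for $u\in\Hg(\Q)$. At each complex embedding of $\K$ the algebra $R$ becomes $\End(W)$ with $\dim W=m$, and the Hodge filtration is given by a subspace $W^0\subset W$.

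Left multiplication by the complex structure of $A$ makes $R$ the homology of an abelian variety $X$ isogenous to a power of $A$. So $X$ is admissible and $t(X)=t(A)$. Its space $F^0$ consists of the elements with image in $W^0$ at every embedding, and its sub-Hodge structures are the left ideals of $R$. A left ideal stable under conjugation by $\Hg(\Q)$ is two-sided. By Lemma \ref{lem:sym}, every non-zero proper subspace of $R$ stable under this conjugation is semistable. We first consider
$$\Lambda=\{x\in R:\ x^\dagger=x,\ \operatorname{Trd}_{R/\K}x=0\},$$
and go through Albert's classification \cite[\S21]{Mum}.

\medskip\noindent
\emph{Types I, II and III.} Here $\K$ is totally real and $m=2h$. The space $W$ is symplectic (types I and II) or orthogonal (type III), and $W^0$ is isotropic of dimension $h$. Self-adjoint elements form $\bigwedge^2W$, respectively $\operatorname{Sym}^2W$. Those with image in $W^0$ form $\bigwedge^2W^0$, respectively $\operatorname{Sym}^2W^0$; they have square zero, hence trace zero. If $h\geq2$, each embedding therefore contributes
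$$k=2h^2,\qquad r=2h^2\mp h-1,\qquad c=r-h(h\mp1)=h^2-1,$$
with the upper signs in the symplectic case. Consequently
$$\beta=\frac{4h^4-(h\pm1)^2}{2h^2(h^2-1)}>2,$$
because $h\pm1<2h$. As $t(A)$ is an integer, $t(A)\geq3$.

The value $h=1$ does not occur in type III, since $\Hg$ would be commutative. In types I and II it corresponds to the two exceptions of the theorem. There we take instead the elements with $x^\dagger=-x$. Each embedding contributes $k=2$, $r=3$, $c=1$, so $\beta=3/2$ and $t(A)\geq2$.

\medskip\noindent
\emph{Type IV.} Now $\K$ is a CM field. At two conjugate embeddings, the spaces $W$ are dual to each other, and the spaces $W^0$ annihilate each other and have dimensions $q$ and $m-q$. Let $\mu$ be the mean value of $q(m-q)$ over such pairs. For one pair, $\Lambda_\C$ is the space of traceless endomorphisms of $W$, and $\Lambda_\C\cap F^0=\Hom(W/W^0,W^0)$. On average $k=m^2$, $r=m^2-1$ and $c=m^2-1-2\mu$. Thus
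\begin{equation}\label{eq:IV1}
t(A)\geq\frac{m^4-1}{m^2(m^2-1-2\mu)}.
\end{equation}

We need a second subspace. Let $H'=R\otimes_\K R$, with the complex structure acting by left multiplication on the first factor. This is again the homology of a variety isogenous to a power of $A$. Let $\iota\in H'$ be the Goldman element \cite[\S3.A]{KMRT}, which acts on $W\otimes W$ by exchanging the factors, and put $\Lambda'=(1-\iota)H'$.

The sub-Hodge structures of $H'$ are its left $R\otimes1$-submodules. Left multiplication by $u\otimes u$, for $u\in R^\times$, permutes them and preserves $\Lambda'$. So does right multiplication by the units of $H'$. A submodule stable under both is a two-sided ideal of the simple algebra $H'$. Hence $\Lambda'$ is semistable by Lemma \ref{lem:sym}.

At each embedding,
$$\Lambda'_\C=\Hom\bigl(W\otimes W,{\textstyle\bigwedge^2}W\bigr),\qquad \Lambda'_\C\cap F^0=\Hom\bigl(W\otimes W,{\textstyle\bigwedge^2}W^0\bigr).$$
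After division by $m^2$, a pair of embeddings contributes $k=m^2$, $r=m(m-1)$ and $c=2q(m-q)$. Thus $\mu>0$ and
\begin{equation}\label{eq:IV2}
t(A)\geq\frac{m^2-1}{2\mu}.
\end{equation}
If $4\mu<m^2-1$, then \eqref{eq:IV2} gives $t(A)>2$. Otherwise \eqref{eq:IV1} gives $t(A)\geq2(m^2+1)/m^2>2$. \qed

\subsection{Proofs of Theorem \ref{th:unitary} and Corollary \ref{cor:G}}

Let $A$ and $A'$ have the same dimension $g$, with $\Hom(A,A')=0$. Let $\Lambda$ be the graph of any isomorphism $H_1(A,\Q)\to H_1(A',\Q)$. For $X=A\times A'$ we have $r=k=2g$, so that $\beta=2g/c$. Every abelian subvariety of $X$ is a product $Y\times Y'$, whose homology meets $\Lambda$ in dimension at most
$$2\min(\dim Y,\dim Y')\leq\dim Y+\dim Y'.$$
Hence $\Lambda$ is semistable.

\begin{proof}[Proof of Theorem \ref{th:unitary}]
Let $\sigma$ be the embedding of $\K$ which has multiplicity $g-q$ in $\Lie A$, and let $\K$ act on $\Lie E$ through $\sigma$. Take $A'=E^g$ and a $\K$-linear isomorphism. The space $F^0$ of $E^g$ is the whole $\overline\sigma$-eigenspace, and that of $A$ meets the $\overline\sigma$-eigenspace in dimension $g-q$. Thus $c=2q$, and Theorem \ref{th:main} gives $t(A\times E)\geq g/q$.

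It remains to check that $t(A\times E)=t(A)$. Let $\omega,\omega'$ be non-zero periods of the two eigenforms of $E$. Let $\Delta,\Delta'$ be the determinants of the $g\times g$ period matrices of the corresponding eigenspaces of $H^1_{dR}(A)$, computed on a $\K$-basis of homology. The Hodge structure $\bigwedge_\K^gH_1(A)$ is a Tate twist of a tensor power of $H_1(E)$ over $\K$. Hodge classes on abelian varieties are absolute \cite{DMOS}, so up to factors in $K_A^\times$ we have
$$\Delta=\omega^{g-q}\omega'^{\,q},\qquad \Delta'=\omega^q\omega'^{\,g-q}$$
(over $\Qb$ this is a theorem of Gross \cite{Gross}). If $\varpi$ is a period of $A$, then $\Delta/\Delta'$ and $\varpi^g/\Delta$ belong to the field defining $t(A)$. Since $g\neq2q$, the numbers $\omega/\omega'$ and $\varpi/\omega$ are algebraic over this field.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:G}]
The variety $X=\mathcal A_o\times\mathcal A_x$ is admissible, because $\mathcal A_o$ satisfies both (dR) and (B). Let $\Lambda$ be the graph of parallel transport along the chosen path; this map is $\K$-linear. In one eigenspace of $\K$, of dimension $g$, the two spaces $F^0$ have codimension $q$. They meet in dimension at least $g-2q$, so $c\leq4q$ and $\beta\geq g/(2q)$. Finally, $K_X(\Theta)$ is algebraic over the field generated by $z(x)$ and $Y(z(x))$.
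\end{proof}

\subsection{Proof of Theorem \ref{th:K3}}

Let $T$ be the transcendental part of $H^2(\Sigma,\Q(1))$, and let $\varpi$ span $T^{1,-1}$. Our assumption forces $m\geq3$. Let $\Cl=\Cl^0\oplus\Cl^1$ be the Clifford algebra of $T$. We use the following facts on the Kuga--Satake construction \cite{Del,AndHK}. The space $\Cl$ is the homology of an abelian variety $A$ defined over $K$, with $F^0=\varpi\Cl_\C$. The map $T\to\End(\Cl)$ given by left multiplication is absolute Hodge, hence compatible with the de Rham $K$-structures. In particular $A$ is admissible.

Put $j=\lfloor(m-1)/2\rfloor$, and let $H=\Cl^\epsilon$ with $\epsilon\equiv j\bmod2$. This is the homology of a factor $X$ of $A$, of dimension $k=2^{m-2}$. Let $\Lambda\subset H$ be spanned by the products of at most $j$ vectors, their number being congruent to $j$ modulo $2$.

\medskip\noindent
\emph{Semistability.} The Hodge group of $T$ is $SO(T)$ by Zarhin's theorem \cite{Zar}. So the sub-Hodge structures of $H$ are its left $\Cl^0$-submodules. Conjugation by an anisotropic vector permutes them and preserves $\Lambda$. If a submodule $I$ is stable under all these conjugations and $v$ is anisotropic, then $I+vI$ is a graded two-sided ideal of $\Cl$. The Clifford algebra is graded simple, so $I=0$ or $I=H$. Lemma \ref{lem:sym} applies.

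\medskip\noindent
\emph{The defect.} Complete $\varpi$ to an ordered basis of $T_\C$, with $\varpi$ in first position. The ordered monomials form a basis of $\Cl_\C$, and $F^0$ is spanned by those containing $\varpi$. Counting monomials gives
$$r=\sum_{i\leq j}\binom{m-1}i,\qquad\dim(\Lambda_\C\cap F^0)=\sum_{i\leq j-1}\binom{m-2}i,\qquad c=\binom{m-2}j.$$
If $m$ is even, then $r=k$ and $\beta=k/c=b_m$. If $m$ is odd, then $r=k+c$ and $2c=\binom{m-1}j$, so that $\beta=k/c-c/k=b_m$.

\medskip\noindent
\emph{The field of definition.} Let $K'$ be the field in the statement, and let $\sigma$ be an automorphism of $\C$ fixing $K'$. It acts semilinearly on $\Cl_\C$ in two ways, $\sigma_B$ and $\sigma_{dR}$, according to the rational structure used. The two corresponding actions on $T_\C$ coincide. So the $\C$-linear map $u=\sigma_{dR}\sigma_B^{-1}$ commutes with left multiplication by $T$. It also commutes with right multiplications and with the grading, since these are endomorphisms of $A$ up to isogeny. Hence $u$ is multiplication by an even central element of $\Cl_\C$, that is, by a scalar.

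It follows that $\sigma_{dR}\Lambda_\C=\Lambda_\C$ for all such $\sigma$, so that $K_X(\Theta)\subset K'$. Theorem \ref{th:main} concludes the proof. \qed

\section{Perspectives}\label{sec:persp}

\subsection{Arbitrary complex abelian varieties}

Condition (B) was used only in step b) of \S\ref{sec:zero}, through a very weak form of Liouville's inequality. The proof goes through whenever non-zero integral linear forms of height $N$ in the entries of $J$ are at least $\exp(-N^{o(1)})$. We expect Theorem \ref{th:main}$(i)$ to hold for every complex abelian variety. The missing case is that of period points which are extremely close to special subvarieties.

\subsection{Other values of $G$-functions}

The method sees only quotients of periods, and it relies on the group law of an abelian variety. It gives nothing for $G$-functions not known to come from geometry. In particular it leaves open two questions of \cite{FR}: the determination of the units of $\G$, and whether the field of fractions of $\G$ contains a Liouville number. Theorem \ref{th:main}$(ii)$ is a statement in the direction of the second question, but it concerns tuples of periods and not individual ones.

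\def\refname{Bibliography}
\begin{thebibliography}{99}

\bibitem{AndBook} Y. Andr\'e, {\em $G$-functions and geometry}, Aspects of Mathematics E13, Vieweg, 1989.

\bibitem{AndCrelle} Y. Andr\'e, $G$-fonctions et transcendance, {\em J. Reine Angew. Math.} {\bf 476} (1996), 95--125.

\bibitem{AndHK} Y. Andr\'e, On the Shafarevich and Tate conjectures for hyperk\"ahler varieties, {\em Math. Ann.} {\bf 305} (1996), 205--248.

\bibitem{AndMot} Y. Andr\'e, {\em Une introduction aux motifs}, Panoramas et Synth\`eses 17, Soc. Math. France, 2004.

\bibitem{Brion} M. Brion, Anti-affine algebraic groups, {\em J. Algebra} {\bf 321} (2009), 934--952.

\bibitem{Chud} G. V. Chudnovsky, {\em Contributions to the theory of transcendental numbers}, Math. Surveys Monogr. 19, Amer. Math. Soc., 1984.

\bibitem{Cohen} P. B. Cohen, Humbert surfaces and transcendence properties of automorphic functions, {\em Rocky Mountain J. Math.} {\bf 26} (1996), 987--1001.

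\bibitem{Del} P. Deligne, La conjecture de Weil pour les surfaces K3, {\em Invent. Math.} {\bf 15} (1972), 206--226.

\bibitem{DMOS} P. Deligne, Hodge cycles on abelian varieties, in {\em Hodge cycles, motives, and Shimura varieties}, Lecture Notes in Math. 900, Springer, 1982.

\bibitem{Dem} J.-P. Demailly, Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie, {\em Ann. Inst. Fourier} {\bf 35} (1985), 189--229.

\bibitem{FR} S. Fischler and T. Rivoal, On the values of $G$-functions, {\em Comment. Math. Helv.} {\bf 89} (2014), 313--341; arXiv:1103.6022.

\bibitem{FR2} S. Fischler and T. Rivoal, Rational approximation to values of $G$-functions, and their expansions in integer bases, arXiv:1512.06534.

\bibitem{Fonseca} T. J. Fonseca, Higher Ramanujan equations and periods of abelian varieties, arXiv:1807.11044.

\bibitem{Gross} B. H. Gross, On the periods of abelian integrals and a formula of Chowla and Selberg, {\em Invent. Math.} {\bf 45} (1978), 193--211.

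\bibitem{KMRT} M.-A. Knus, A. Merkurjev, M. Rost and J.-P. Tignol, {\em The book of involutions}, Amer. Math. Soc., 1998.

\bibitem{KSV} T. Kreutz, M. Shen and C. Vial, De Rham--Betti classes with coefficients, arXiv:2206.08618.

\bibitem{MM} B. Mazur and W. Messing, {\em Universal extensions and one dimensional crystalline cohomology}, Lecture Notes in Math. 370, Springer, 1974.

\bibitem{Mum} D. Mumford, {\em Abelian varieties}, Oxford University Press, 1970.

\bibitem{OpenAI} OpenAI, Monodromy and algebraic relations among periods, preprint, edition of 11 December 2026.

\bibitem{PhCrit} P. Philippon, Crit\`eres pour l'ind\'ependance alg\'ebrique, {\em Publ. Math. IH\'ES} {\bf 64} (1986), 5--52.

\bibitem{PhZero} P. Philippon, Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs, {\em Bull. Soc. Math. France} {\bf 114} (1986), 355--383; errata, {\bf 115} (1987), 397--398.

\bibitem{SW} H. Shiga and J. Wolfart, Criteria for complex multiplication and transcendence properties of automorphic functions, {\em J. Reine Angew. Math.} {\bf 463} (1995), 1--25.

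\bibitem{WActa} M. Waldschmidt, Groupes alg\'ebriques et grands degr\'es de transcendance, {\em Acta Math.} {\bf 156} (1986), 253--302.

\bibitem{Wsurvey} M. Waldschmidt, Transcendence of periods: the state of the art, {\em Pure Appl. Math. Q.} {\bf 2} (2006), 435--463.

\bibitem{Xiang} Xiang, Joint algebraic independence of Gamma values, prime logarithms, odd zeta and even beta values, arXiv:2612.21001.

\bibitem{Zar} Yu. G. Zarhin, Hodge groups of K3 surfaces, {\em J. Reine Angew. Math.} {\bf 341} (1983), 193--220.

\bibitem{CMdeg} Degrees and intersections of CM elliptic period fields over the field of Gamma values, preprint, arXiv:2612.32259.

\bibitem{Ising} Odd Ising periods and their algebraic relations, preprint, arXiv:2612.33855.

\end{thebibliography}
\end{document}
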